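\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm,algpseudocode}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newenvironment{proofof}[1]{\bigskip\noindent{\it Proof of #1.}\quad}{\qed\par\vskip 4mm\par}

\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bth}{\boldsymbol{\theta}}
\newcommand{\bga}{\boldsymbol{\gamma}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator*{\E}{\mathbb{E}}
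\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title{A Sharp Threshold for Sampling Low-Discrepancy Colorings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By Spencer's theorem, a set system with $m$ sets has exponentially many colorings of discrepancy $O(\sqrt m)$. Cai, Chen, Shu, Wang and Zou raised the question of sampling these colorings efficiently and gave a sampler of linear min-entropy. We determine the discrepancy $\lambda$ at which it becomes possible to sample them \emph{uniformly} and to count them approximately.
\begin{enumerate}
\item For $\bA\in\{0,1\}^{n\times n}$ there is a sharp computational threshold at $\frac12\sqrt{n\ln n}$. For $\lambda\ge(\frac12+\epsilon)\sqrt{n\ln n}$, both tasks take polynomial time, although the good colorings can form an $\exp(-n^{1/2-O(\epsilon)})$ fraction of the cube. For $6\sqrt n\le\lambda\le(\frac12-\epsilon)\sqrt{n\ln n}$, both are impossible unless $\mathsf{NP}=\mathsf{RP}$. At Spencer's bound, it is hard even to come within $o(n)$ of the optimal min-entropy.
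\item For $\bA\in\{0,1\}^{m\times n}$ with $m\le n\le\mathrm{poly}(m)$, the worst-case threshold is $m^{1\pm o(1)}$, which is quadratically larger than Spencer's bound.
\end{enumerate}
The algorithms rest on a version of Pr\'ekopa's theorem for the Boolean cube: the marginals of a slightly softened polytope are log-concave up to a constant factor.
\end{abstract}

\section{Introduction}\label{sec:intro}
For $\bA\in[-1,1]^{m\times n}$ and $\lambda>0$, let
\[
\cS_{\bA}(\lambda):=\{\bx\in\{\pm1\}^n:\|\bA\bx\|_\infty\le\lambda\}
\]
be the set of \emph{good} colorings. Spencer \cite{Spencer} proved that $\cS_{\bA}(6\sqrt n)$ is nonempty for every $\bA\in\{0,1\}^{n\times n}$, and that a larger constant makes it exponentially large. A uniformly random coloring only guarantees $O(\sqrt{n\log n})$. Since the work of Bansal \cite{Bansal}, we know that the gain over a random coloring costs nothing computationally if one good coloring is all we want.

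Often one wants a random good coloring. In experimental design, rerandomization \cite{MR} assigns treatments by a uniformly random coloring subject to balance constraints. It is implemented by rejection, so it is efficient only when good colorings are common. Cai, Chen, Shu, Wang and Zou \cite{CCSWZ} posed the problem of sampling in Spencer's setting. Their algorithm has discrepancy $O(\sqrt m)$ and outputs no string with probability more than $O(1.9^{-0.9n})$. This guarantee allows a distribution that misses all but an exponentially small fraction of the good colorings.

This leaves two questions. Can one sample uniformly at Spencer's bound? If not, can one do better than rejection at all? We show that the answers are no and yes, and we locate the transition.

\subsection{Our Results}
An \emph{efficient sampler} takes $\bA$, $\lambda$ and $\xi>0$, runs in time $\mathrm{poly}(m,n,\log\frac1\xi)$, and has output within total variation distance $\xi$ of the uniform distribution on $\cS_{\bA}(\lambda)$. An \emph{FPRAS} estimates $|\cS_{\bA}(\lambda)|$ within a factor $1\pm\xi$, with probability $2/3$, in time $\mathrm{poly}(m,n,\frac1\xi)$.

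We call a family of instances \emph{$g$-hard} if, unless $\mathsf{NP}=\mathsf{RP}$, no randomized polynomial time algorithm achieves any one of the following on the family:
\begin{enumerate}
\item[(a)] total variation distance at most $1/2$ from the uniform distribution on $\cS_{\bA}(\lambda)$;
\item[(b)] an output in $\cS_{\bA}(\lambda)$ with min-entropy at least $\log_2|\cS_{\bA}(\lambda)|-g$;
\item[(c)] an estimate of $|\cS_{\bA}(\lambda)|$ within a factor $2^g$, with probability $2/3$.
\end{enumerate}
In hardness statements, $\lambda$ is any polynomial time computable function of the number of rows in the stated range. Our main result concerns square matrices.

\begin{theorem}\label{thm:square}
Fix $\epsilon\in(0,\frac12)$ and consider $\bA\in\{0,1\}^{n\times n}$ for large $n$.
\begin{enumerate}
\item If $\lambda\ge(\frac12+\epsilon)\sqrt{n\ln n}$, there are an efficient sampler and an FPRAS.
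\item If $\lambda=C\sqrt n$ with $6\le C\le(\frac12-\epsilon)\sqrt{\ln n}$, the problem is $\Omega(ne^{-4C^2})$-hard.
\end{enumerate}
\end{theorem}

For a random matrix and $\lambda=c\sqrt{n\ln n}$ with $c<1/\sqrt2$, the expected fraction of good colorings is at most $\exp(-n^{1-2c^2-o(1)})$. So rejection fails below $c=1/\sqrt2$, and the threshold $c=1/2$ lies strictly inside the range where good colorings are very rare. For constant $C$, the second part says that every efficient algorithm falls $\Omega(n)$ short of the optimal min-entropy on some inputs. Hence a linear loss of entropy, as in \cite{CCSWZ}, is unavoidable.

Spencer's bound $O(\sqrt m)$ holds for any number of columns $n\ge m$. In this setting, the gap between finding and sampling is polynomial.

\begin{theorem}\label{thm:rect}
There is a constant $K$ such that the following hold.
\begin{enumerate}
\item For $\bA\in[-1,1]^{m\times n}$ with $n\ge m$ and $\lambda\ge Km\ln^{5/2}(2n)$, there are an efficient sampler and an FPRAS.
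\item For fixed $\epsilon>0$ and $6\sqrt m\le\lambda\le m^{1-\epsilon}$, the problem for $\bA\in\{0,1\}^{m\times n}$ with $m\le n\le m^2$ is $\Omega(m^2/\lambda^2)$-hard.
\end{enumerate}
\end{theorem}

Both algorithms come from one criterion. Up to logarithmic factors, sampling is easy once the entropy lost to the constraints is smaller than the slack in the discrepancy bound.

\begin{theorem}\label{thm:criterion}
There is a constant $K$ with the following property. Let $\bA\in[-1,1]^{m\times n}$ and $\ell=\ln(15mn)$. There are an efficient sampler and an FPRAS for all instances such that, for some $T\ge K\ell^{5/2}$,
\[
|\cS_{\bA}(\lambda-T)|\ge2^n\exp\big(-T/(K\ell^{3/2})\big).
\]
\end{theorem}

The main technical result is Theorem~\ref{thm:prekopa}. Pr\'ekopa's theorem \cite{Prekopa} implies that the Gaussian measure of a polytope is a log-concave function of its right-hand sides. We prove the same for the uniform measure on $\{\pm1\}^n$, up to a constant factor, after softening the facets at a polylogarithmic scale.

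\subsection{Related Works}
\paragraph{Finding a good coloring.} Efficient versions of Spencer's theorem were given in \cite{Bansal,LM,Rothvoss}; see the monograph \cite{BN}. Guo, Fang and Lu recently proved the Koml\'os conjecture and made it algorithmic \cite{GFL1,GFL2}. None of these algorithms is designed to have a uniform output.

\paragraph{Random colorings.} The closest earlier work is \cite{CCSWZ}, which also gives samplers of linear min-entropy in the settings of Beck--Fiala and Banaszczyk. Harshaw et al.\ \cite{HSSZ} measure randomness by the covariance of the coloring. For random matrices, $\cS_{\bA}(\lambda)$ is essentially the solution set of the symmetric binary perceptron \cite{APZ}, and El Alaoui and Gamarnik \cite{EG} rule out restricted classes of samplers for it. Our lower bound applies to all efficient algorithms, on worst-case inputs. It uses the second moment method as in \cite{APZ}, and it combines set splitting constraints into dense rows as Charikar, Newman and Nikolov \cite{CNN} do in their hardness result for discrepancy minimization.

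\paragraph{Integer points in polytopes.} The algorithms for multidimensional knapsack \cite{MS,Dyer} run in polynomial time for a constant number of constraints. Kannan and Vempala \cite{KV} sample lattice points in polytopes that contain a large Euclidean ball, which does not cover subsets of the cube. Invariance principles for polytopes \cite{HKM} compare the cube with Gaussian space up to an additive error, which is too large for sets as small as ours.

\paragraph{Log-concavity on the cube.} Other discrete analogues of log-concavity appear in \cite{OV,KL,ES}. As in the classical proof of the Pr\'ekopa--Leindler inequality, we induct on the number of variables. We also borrow from Chatterjee and Dembo \cite{CD} and Eldan \cite{Eldan} the idea of exploiting a potential whose set of gradients has low complexity. The passage from covariance bounds to rapid mixing is the spectral independence theorem of Anari, Liu and Oveis Gharan \cite{ALO}.

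\subsection{Discussion}
We made no attempt to optimize the running time or the logarithmic factors. Below the threshold, we do not know whether the entropy loss $ne^{-4C^2}$ of Theorem~\ref{thm:square} can be attained. It would also be interesting to find the thresholds in the Beck--Fiala and Koml\'os settings.

Theorem~\ref{thm:criterion} depends only logarithmically on the number of rows, so it applies to prefix constraints whenever its counting hypothesis holds. We make no progress on the other question studied in \cite{CCSWZ}, Spencer's conjecture that the prefix discrepancy is $O(\sqrt m)$.

\paragraph{Organization.} Section~\ref{sec:prel} fixes notation and states the results we quote. Section~\ref{sec:overview} outlines the proofs. Section~\ref{sec:prekopa} proves the Pr\'ekopa inequality, Section~\ref{sec:alg} gives the algorithms, and Section~\ref{sec:hard} proves hardness.

\section{Preliminaries}\label{sec:prel}
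We write $\ba_j$ for row $j$ of $\bA$, $\bx(i)$ for entry $i$ of $\bx$, and $\bx(R):=\sum_{i\in R}\bx(i)$. The symbol $\E_{\bx}$ denotes the average over the uniform cube. We let $t_+:=\max\{t,0\}$. In the algorithms, exponentials are computed to polynomially many bits; we suppress the resulting negligible error.

\paragraph{The soft maximum.} For $\bs\in\R^M$ let $U(\bs):=\ln\sum_{a=1}^Me^{\bs(a)}$. This function is convex, and $|U(\bs)-U(\bs')|\le\|\bs-\bs'\|_\infty$.

\paragraph{Glauber dynamics.} For a distribution $\mu$ on $\{\pm1\}^n$ with full support, the Glauber dynamics repeatedly picks a random coordinate and resamples it given the others. The influence matrix of $\mu$ has zero diagonal and off-diagonal entries
\[
\Psi(i,j)=\Pr[\bx(j)=1\mid\bx(i)=1]-\Pr[\bx(j)=1\mid\bx(i)=-1]=\frac{\Cov(\bx(i),\bx(j))}{\Var(\bx(i))}.
\]

\begin{theorem}[\cite{ALO}]\label{thm:alo}
Let $0\le\alpha_k<k-1$ for $2\le k\le n$. Suppose that, after fixing any $n-k$ coordinates to any values, the influence matrix of the remaining $k$ coordinates has largest eigenvalue at most $\alpha_k$. Then the Glauber dynamics has spectral gap at least $\frac1n\prod_{k=2}^n\big(1-\frac{\alpha_k}{k-1}\big)$.
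\end{theorem}

\paragraph{Set splitting.} An instance is a list of $4$-element subsets of $[g]$, called clauses. An assignment $\bu\in\{\pm1\}^g$ \emph{splits} a clause $C$ if $\bu(C)=0$. We use the following consequence of the PCP theorem.

\begin{theorem}[\cite{Guruswami,CNN}]\label{thm:pcp}
There are constants $b_0$ and $\phi>0$ such that the following is $\mathsf{NP}$-hard. Given an instance in which every element lies in at least one and at most $b_0$ clauses, distinguish whether some assignment splits all clauses, or every assignment leaves at least a $\phi$ fraction of them unsplit.
\end{theorem}

\section{Overview}\label{sec:overview}
Suppose that the good colorings form an $e^{-k}$ fraction of the cube. Up to logarithmic factors, raising $\lambda$ by one should multiply their number by $e^{k/\lambda}$. The threshold is the point where $k\approx\lambda$.

\paragraph{Sampling.} If $k\ll\lambda$, we can replace the hard constraints by a penalty with a small slope $\eta$, and return to the hard constraints by rejection. The soft weight of $\bx$ has the form $e^{-U(\bs+\bB\bx)}$, where $\bB$ has entries at most $\eta$. For Gaussian variables, all marginals of such a weight would be log-concave, and covariance bounds would follow.

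We sum out Boolean variables one at a time and track the failure of log-concavity. Summing out a variable costs only the \emph{square} of the curvature of the marginal along that variable. Moreover, among $j$ remaining variables there is always one with curvature about $\eta/\sqrt j$. The reason is that the total curvature is the correlation of $\bx$ with the gradient of the potential, and this gradient is a mixture of a few fixed vectors. Bounding that correlation requires concentration, which the induction hypothesis supplies. The total error is therefore about $\sum_j\eta^2/j$, which is below $1$ already for inverse polylogarithmic $\eta$.

\paragraph{Hardness.} If $k\gg\lambda$, a typical good coloring has many rows at the boundary. We take random rows and add a second copy of each, extended by some set splitting clauses on a few new variables. If these clauses are split, the copy imposes no new constraint. Otherwise it removes the colorings that were at the boundary. Over all rows, this loss outweighs the entropy of the new variables, so a uniform sample reveals a nearly satisfying assignment.

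\section{A Pr\'ekopa Inequality on the Boolean Cube}\label{sec:prekopa}
Let $\bB\in[-\eta,\eta]^{M\times n}$ have columns $\bb_1,\dots,\bb_n$. For $I\subseteq[n]$, $\bs\in\R^M$ and $\bth\in\R^I$, define
\[
\Lambda_I(\bs,\bth):=\ln\E_{\bx\in\{\pm1\}^I}\exp\Big(\ip{\bth,\bx}-U\Big(\bs+\sum_{i\in I}\bx(i)\bb_i\Big)\Big).
\]
Let $\mu_{I,\bs,\bth}$ be the distribution on $\{\pm1\}^I$ proportional to the expression being averaged. When $I$ shrinks, vectors indexed by $I$ are restricted without comment.

\begin{theorem}\label{thm:prekopa}
There is a constant $K_0\ge10$ such that the following holds. Let $0<\delta\le1$, $\ell\ge\ln(3Mn)$ and $0<\eta\le\delta/(K_0\ell^{3/2})$. Then for all $I\subseteq[n]$, $\bs,\bz\in\R^M$ and $\bga\in[-1,1]^I$,
\[
\Lambda_I(\bs+\bz,\bga)+\Lambda_I(\bs-\bz,-\bga)-2\Lambda_I(\bs,\vec0)\le(1+\delta)\|\bga\|_2^2+1.
\]
\end{theorem}

The induction must allow arbitrary $\bth$, so we weight each variable by a proxy for its variance. Let
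\[
v(t):=\min\{1,40e^{-2|t|}\},\qquad V_I(\bth):=\sum_{i\in I}v(\bth(i)).
\]
Since $e^{-2|u|}\le\cosh^{-2}u\le\min\{1,4e^{-2|u|}\}$, we have
\begin{equation}\label{eq:v}
\begin{aligned}
\cosh^{-2}u&\le v(t)&&\text{if }|u-t|\le1.1,\\
v(t)&\le50\cosh^{-2}u&&\text{if }|u-t|\le0.1,\\
v(t)&\le e^2v(u)&&\text{if }|u-t|\le1.
\end{aligned}
\end{equation}
Recall that $(\ln\cosh)''=\cosh^{-2}$, and note that $\eta\le\min\{\delta,0.1\}$.

Put $\kappa:=K_1\eta^2\ell^2/\delta$, where $K_1$ is an absolute constant fixed in the proof below. We then take $K_0^2\ge K_1$, so that $\kappa\ln(1+n)\le1$. Call $I$ \emph{regular} if for all $\bs,\bz\in\R^M$, $\bth\in\R^I$ and $\bga\in[-1,1]^I$,
\begin{multline}\label{eq:regular}
\Lambda_I(\bs+\bz,\bth+\bga)+\Lambda_I(\bs-\bz,\bth-\bga)-2\Lambda_I(\bs,\bth)\\
\le(1+\delta)\sum_{i\in I}v(\bth(i))\bga(i)^2+\kappa\ln\big(1+V_I(\bth)\big).
\end{multline}
Theorem~\ref{thm:prekopa} follows once every $I$ is regular. For $i\in I$, define the marginal along variable $i$ and its curvature by
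\[
f_{i,\bs,\bth}(t):=\Lambda_{I\setminus\{i\}}(\bs+t\bb_i,\bth),\qquad
c_i(\bs,\bth):=\sum_{x=\pm1}\big|f_{i,\bs,\bth}(x+2)-2f_{i,\bs,\bth}(x)+f_{i,\bs,\bth}(x-2)\big|.
\]
The function $f_{i,\bs,\bth}$ is $\eta$-Lipschitz, so $c_i\le8\eta$. The next lemma, proved in Section~\ref{sec:curvature}, shows that the average curvature is much smaller.

\begin{lemma}\label{lem:curvature}
Suppose that $I\ne\emptyset$ and every proper subset of $I$ is regular. Then for all $\bs$ and $\bth$,
\[
\sum_{i\in I}v(\bth(i))\,c_i(\bs,\bth)\le K_2\,\eta\ell\sqrt{1+V_I(\bth)},
\]
where $K_2$ is an absolute constant that does not depend on $K_0$ or $K_1$.
\end{lemma}

\begin{proofof}{Theorem~\ref{thm:prekopa}}
We show by induction on $|I|$ that $I$ is regular. The empty set is regular because $U$ is convex. Let $I\ne\emptyset$, fix $\bs,\bz,\bth,\bga$, and write $v_i:=v(\bth(i))$ and $V:=V_I(\bth)$.

\paragraph{Choosing a variable.} Apply Lemma~\ref{lem:curvature} at $(\bs+\bz,\bth+\bga)$ and at $(\bs-\bz,\bth-\bga)$. By the last inequality in \eqref{eq:v} and averaging with weights $v_i$, some $i\in I$ satisfies
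\[
c:=c_i(\bs+\bz,\bth+\bga)+c_i(\bs-\bz,\bth-\bga)\le2e^3K_2\,\eta\ell\,\frac{\sqrt{1+V}}{V}.
\]
If $V<1$, we use $c\le16\eta$ instead. In both cases, for an absolute constant $K_1$,
\begin{equation}\label{eq:c}
c^2\le\frac{K_1\eta^2\ell^2}{1+V}=\frac{\delta\kappa}{1+V}.
\end{equation}

\paragraph{Using the hypothesis.} Let $f:=f_{i,\bs,\bth}$ and $f_\pm:=f_{i,\bs\pm\bz,\bth\pm\bga}$. Define $m_\pm$ and $h_\pm$ by $f_\pm(x)=m_\pm+h_\pm x$ for $x\in\{\pm1\}$. Then $|h_\pm|\le\eta$. Put $h:=(h_++h_-)/2$ and $\Delta:=(h_+-h_-)/2$.

Let $E$ be the right side of \eqref{eq:regular} for $I\setminus\{i\}$. For $x\in\{\pm1\}$ and $\sigma\in\{-1,0,1\}$, apply \eqref{eq:regular} to $I\setminus\{i\}$ with center $\bs+x\bb_i$ and displacement $\bz+2\sigma\bb_i$. This gives
\[
2f(x)+E\ge f_+(x+2\sigma)+f_-(x-2\sigma)\ge f_+(x)+f_-(x)+4\sigma\Delta-c|\sigma|.
\]
The second inequality holds because the affine interpolant of $f_\pm$ at $\pm1$ errs at $\pm3$ by one of the second differences counted in $c$. The best choice of $\sigma$ yields
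\[
2f(x)+E\ge m_++m_-+2hx+(4|\Delta|-c)_+.
\]

\paragraph{Summing out the variable.} Since $e^{\Lambda_I(\bs,\bth)}$ is the average of $e^{\bth(i)x+f(x)}$ over $x=\pm1$, we obtain
\[
2\Lambda_I(\bs,\bth)\ge m_++m_-+2\ln\cosh(\bth(i)+h)+(4|\Delta|-c)_+-E.
\]
On the other hand,
\[
\Lambda_I(\bs\pm\bz,\bth\pm\bga)=m_\pm+\ln\cosh\big(\bth(i)+h\pm(\bga(i)+\Delta)\big).
\]
All three arguments of $\cosh$ are within $1.1$ of $\bth(i)$. By \eqref{eq:v}, the left side of \eqref{eq:regular} is at most
\[
E+v_i(\bga(i)+\Delta)^2-(4|\Delta|-c)_+
\le E+(1+\delta)v_i\bga(i)^2+\Big[\frac{2v_i\Delta^2}{\delta}-(4|\Delta|-c)_+\Big].
\]
If $|\Delta|>c/2$, the bracket is at most $2\Delta^2/\delta-2|\Delta|\le0$, because $|\Delta|\le\eta\le\delta$. Otherwise, by \eqref{eq:c}, it is at most
\[
\frac{v_ic^2}{2\delta}\le\frac{\kappa v_i}{1+V}\le\kappa\ln(1+V)-\kappa\ln(1+V-v_i).
\]
Substituting the value of $E$ proves \eqref{eq:regular} for $I$.
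\end{proofof}

\subsection{Proof of Lemma~\ref{lem:curvature}}\label{sec:curvature}
Fix $\bs$ and $\bth$, and write $v_i:=v(\bth(i))$ and $V:=V_I(\bth)$. In this subsection, expectations are taken under $\mu_{I,\bs,\bth}$, and $\bar\bx$ is the mean of $\bx$. We first derive concentration from the hypothesis on proper subsets.

\begin{claim}\label{clm:max}
For every finite nonempty $W\subseteq[-1,1]^I$,
\[
\E\max_{\bw\in W}\ip{\bw,\bx-\bar\bx}\le(\ln|W|+4)\sqrt{1+V}.
\]
\end{claim}

\begin{proof}
Fix any $j\in I$. Since $U$ is Lipschitz, for every $\bth'$ the value $\Lambda_I(\bs,\bth')$ is within $\eta$ of $\Lambda_{I\setminus\{j\}}(\bs,\bth')+\ln\cosh\bth'(j)$. The set $I\setminus\{j\}$ is regular, and its error term is at most $1$. Together with \eqref{eq:v}, this gives, for $\bga\in[-1,1]^I$,
\[
\ln\E e^{\ip{\bga,\bx-\bar\bx}}+\ln\E e^{-\ip{\bga,\bx-\bar\bx}}
=\Lambda_I(\bs,\bth+\bga)+\Lambda_I(\bs,\bth-\bga)-2\Lambda_I(\bs,\bth)
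\le2\sum_{i\in I}v_i\bga(i)^2+2.
\]
The second logarithm is nonnegative by Jensen's inequality. With $\beta:=(1+V)^{-1/2}$, we conclude that $\E e^{\beta\ip{\bw,\bx-\bar\bx}}\le e^4$ for each $\bw\in W$. Hence
\[
\beta\,\E\max_{\bw\in W}\ip{\bw,\bx-\bar\bx}\le\ln\sum_{\bw\in W}\E e^{\beta\ip{\bw,\bx-\bar\bx}}\le\ln|W|+4.\qedhere
\]
\end{proof}

Next we express curvature as a covariance. Let $\by:=\bs+\sum_{i\in I}\bx(i)\bb_i$, and for $\sigma\in\{\pm1\}$ define
\[
H_i^\sigma(\bx):=\exp\big(U(\by)-U(\by+2\sigma\bb_i)\big)\in[e^{-2\eta},e^{2\eta}].
\]
Writing $f_i:=f_{i,\bs,\bth}$, we have
\[
\E[H_i^\sigma\mid\bx(i)=x]=\exp\big(f_i(x+2\sigma)-f_i(x)\big).
\]
The logarithms of these two conditional expectations differ by $|f_i(\sigma+2)-2f_i(\sigma)+f_i(\sigma-2)|$ in absolute value. The conditional expectations themselves differ by $2\,|\Cov(\bx(i),H_i^\sigma)|/\Var(\bx(i))$.

Also, $\Var(\bx(i))=\cosh^{-2}(\bth(i)+h)$, where $h=(f_i(1)-f_i(-1))/2\in[-\eta,\eta]$. So $v_i\le50\Var(\bx(i))$ by \eqref{eq:v}, and
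\begin{equation}\label{eq:cov}
v_i\,c_i(\bs,\bth)\le100e^{2\eta}\sum_{\sigma=\pm1}\big|\Cov(\bx(i),H_i^\sigma)\big|.
\end{equation}

Fix $\sigma$, and let $d_i\in\{\pm1\}$ be the sign of $\Cov(\bx(i),H_i^\sigma)$. Define the probability vector $\pi(a):=e^{\by(a)-U(\by)}$ on $[M]$. It depends on $\bx$ but not on $i$. The numbers $u_{a,i}:=1-e^{2\sigma\bb_i(a)}$ do not depend on $\bx$, and $|u_{a,i}|\le3\eta<1$. Therefore
\[
H_i^\sigma=\frac1{1-\sum_a\pi(a)u_{a,i}}
=1+\sum_{k\ge1}\ \sum_{a_1,\dots,a_k}\pi(a_1)\cdots\pi(a_k)\,u_{a_1,i}\cdots u_{a_k,i}.
\]
Let $W_k\subseteq[-1,1]^I$ consist of the at most $M^k$ vectors with entries $d_iu_{a_1,i}\cdots u_{a_k,i}/(3\eta)^k$. For each $k$, the inner sum above is a convex combination whose coefficients are the same for all $i$. By Claim~\ref{clm:max},
\begin{align*}
\sum_{i\in I}\big|\Cov(\bx(i),H_i^\sigma)\big|
&=\E\sum_{i\in I}d_i\big(\bx(i)-\bar\bx(i)\big)(H_i^\sigma-1)\\
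&\le\sum_{k\ge1}(3\eta)^k\,\E\max_{\bw\in W_k}\ip{\bw,\bx-\bar\bx}\\
&\le\sum_{k\ge1}(3\eta)^k(k\ell+4)\sqrt{1+V}=O\big(\eta\ell\sqrt{1+V}\big).
\end{align*}
Combining this with \eqref{eq:cov} proves the lemma.\qed

\section{Sampling and Counting above the Threshold}\label{sec:alg}
Throughout this section, $\bA\in[-1,1]^{m\times n}$, $\ell:=\ln(15mn)$ and $\eta:=\delta/(K_0\ell^{3/2})$ for a fixed $\delta\in(0,1]$. Theorem~\ref{thm:prekopa} then applies whenever $M\le2m+3$. For $\lambda\in\R$, define
\[
F_\lambda(\bx):=\Big(1+\sum_{j=1}^m2e^{-\eta\lambda}\cosh(\eta\ip{\ba_j,\bx})\Big)^{-1},\qquad Z(\lambda):=\E_{\bx}F_\lambda(\bx),
\]
and let $\mu_\lambda$ be the distribution proportional to $F_\lambda$. We have $F_\lambda(\bx)=e^{-U(\bs+\bB\bx)}$, where $\bB$ has the $M:=2m+1$ rows $\vec0,\pm\eta\ba_1,\dots,\pm\eta\ba_m$ and $\bs=(0,-\eta\lambda,\dots,-\eta\lambda)$. Note that $F_\lambda\le1$ everywhere and $F_\lambda\ge1/M$ on $\cS_{\bA}(\lambda)$.

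\begin{theorem}\label{thm:alg}
Suppose that $Z(\lambda-T)\ge e^{-\eta T/2}$ for some $T\ge8/\eta$. Then Algorithm~\ref{alg:sample} is an efficient sampler for $\cS_{\bA}(\lambda)$, and there is an FPRAS for $|\cS_{\bA}(\lambda)|$.
\end{theorem}

\begin{algorithm}[H]
\caption{Sampling a good coloring}\label{alg:sample}
\begin{algorithmic}[1]
\Function{SampleColoring}{$\bA,\lambda,\xi$}
\For{$R=\Theta(m\log\frac2\xi)$ rounds}
\State Draw $\bx$ from $\mu_\lambda$ by Glauber dynamics, to total variation error $\xi/(2R)$.
\State If $\|\bA\bx\|_\infty\le\lambda$, return $\bx$ with probability $1/(MF_\lambda(\bx))$.
\EndFor
\State \Return $\bot$
\EndFunction
\end{algorithmic}
\end{algorithm}

The analysis uses two lemmas, which we prove in Section~\ref{sec:twolemmas}.

\begin{lemma}\label{lem:mix}
For every $\lambda$, the Glauber dynamics for $\mu_\lambda$ reaches total variation error $\xi$ in $n^{O(1)}\log\frac2\xi$ steps. The same holds after fixing any coordinates.
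\end{lemma}

\begin{lemma}\label{lem:accept}
Under the hypothesis of Theorem~\ref{thm:alg}, $|\cS_{\bA}(\lambda)|\ge e^{-10}\,2^nZ(\lambda)$.
\end{lemma}

\begin{proofof}{Theorem~\ref{thm:alg}}
With an exact sample from $\mu_\lambda$, a round returns each good coloring with the same probability $1/(2^nMZ(\lambda))$. By Lemma~\ref{lem:accept}, it succeeds with probability
\[
p=\frac{|\cS_{\bA}(\lambda)|}{2^nMZ(\lambda)}=\Omega(1/m).
\]
So all $R$ rounds fail with probability at most $\xi/2$, and inexact sampling adds at most $\xi/2$ to the error. Lemma~\ref{lem:mix} bounds the running time.

For counting, write $|\cS_{\bA}(\lambda)|=pM\cdot F_\lambda(\vec1)/\mu_\lambda(\vec1)$. We estimate $p$ by repeating rounds. The number $\mu_\lambda(\vec1)$ is a product of $n$ conditional marginals, each at least $(1-\tanh\eta)/2\ge1/3$. By Lemma~\ref{lem:mix}, each of them can be estimated to relative error $O(\xi/n)$ in polynomial time.
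\end{proofof}

\begin{proofof}{Theorem~\ref{thm:criterion}}
Take $\delta=1$. We have $Z(\lambda-T)\ge2^{-n}|\cS_{\bA}(\lambda-T)|/M$ and $\ln M\le\ell$. For large $K$, the hypothesis of Theorem~\ref{thm:alg} follows.
\end{proofof}

\subsection{Proofs of Lemmas~\ref{lem:mix} and~\ref{lem:accept}}\label{sec:twolemmas}

\begin{proofof}{Lemma~\ref{lem:mix}}
Fixing coordinates of $\mu_\lambda$ produces a distribution $\mu_{I,\bs',\vec0}$. Let $\bga\in\R^I$ be a unit vector, let $X:=\ip{\bga,\bx}$ under this distribution, and let $X'$ be an independent copy of $X$. Theorem~\ref{thm:prekopa} with $\bz=\vec0$ gives
\[
1+\Var X\le\E\cosh(X-X')=\E e^X\cdot\E e^{-X}\le e^3.
\]
Every conditional marginal lies in $[\frac{1-\tanh\eta}2,\frac{1+\tanh\eta}2]$. Hence each coordinate has variance at least $0.99$, and each influence is at most $0.1$ in absolute value. Theorem~\ref{thm:alo} therefore applies with $\alpha_k=\min\{21,(k-1)/10\}$ and gives a spectral gap $n^{-O(1)}$. The dynamics is reversible with nonnegative spectrum, and every state has probability at least $3^{-n}$. The mixing bound follows.
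\end{proofof}

\begin{proofof}{Lemma~\ref{lem:accept}}
Let $G(u):=\ln Z(\lambda)-\ln Z(\lambda-u)$. The vector $\bs$ is affine in $\lambda$, so Theorem~\ref{thm:prekopa} with $\bga=\vec0$ gives $G(u)\le\frac12G(2u)+\frac12$. Choose $t\in[8/\eta,16/\eta)$ such that $T/t$ is a power of two. Since $Z(\lambda)\le1$, we have $G(T)\le\eta T/2$. Iterating yields $G(t)\le\eta t/2+1$.

If $\bx\notin\cS_{\bA}(\lambda)$, the sum in the definition of $F_\lambda(\bx)$ is at least $1$, so $F_{\lambda-t}(\bx)\le2e^{-\eta t}F_\lambda(\bx)$. Consequently,
\[
e^{-\eta t/2-1}Z(\lambda)\le Z(\lambda-t)\le2^{-n}|\cS_{\bA}(\lambda)|+2e^{-\eta t}Z(\lambda).
\]
Finally, $e^{-\eta t/2-1}-2e^{-\eta t}\ge e^{-8}(e^{-1}-2e^{-4})\ge e^{-10}$.
\end{proofof}

\subsection{The Algorithmic Parts of Theorems~\ref{thm:square} and~\ref{thm:rect}}
It remains to bound $Z$ from below. The Pr\'ekopa inequality also provides a Boolean substitute for the \v{S}id\'ak--Khatri inequality.

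\begin{lemma}\label{lem:sidak}
Let $1\le k\le m+1$, $\bw_1,\dots,\bw_k\in[-1,1]^n$ and $t:=\ln(2k)/\eta$. Suppose that $\lambda_1,\dots,\lambda_k\ge t$ satisfy
\[
p_j:=4\exp\Big(-\frac{(\lambda_j-t)^2}{2(1+\delta)n}\Big)\le\frac12\qquad\text{for all }j.
\]
Then
\[
\E_{\bx}\Big(1+\sum_{j=1}^k2e^{-\eta\lambda_j}\cosh(\eta\ip{\bw_j,\bx})\Big)^{-1}\ge\exp\Big(-1-2\sum_{j=1}^kp_j\Big).
\]
\end{lemma}

\begin{proof}
Let $F^{(j)}$ be the weight formed from the first $j$ terms, and let $\nu_j$ be the distribution proportional to it. Each $\nu_j$ is invariant under $\bx\mapsto-\bx$. So Theorem~\ref{thm:prekopa} gives, for $0\le\beta\le1$,
\[
\ln\E_{\nu_{j-1}}e^{\beta\ip{\bw_j,\bx}}\le\frac{(1+\delta)\beta^2n+1}2.
\]
If $\lambda_j-t\le n$, take $\beta=(\lambda_j-t)/((1+\delta)n)$. By Markov's inequality, the event $|\ip{\bw_j,\bx}|\le\lambda_j-t$ has $\nu_{j-1}$-probability at least $1-p_j$. If $\lambda_j-t>n$, this event always holds. On this event, $F^{(j-1)}/F^{(j)}\le1+2e^{-\eta t}=1+1/k$. Thus
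\[
\frac{\E_{\bx}F^{(j)}}{\E_{\bx}F^{(j-1)}}=\E_{\nu_{j-1}}\frac{F^{(j)}}{F^{(j-1)}}\ge\frac{1-p_j}{1+1/k}\ge e^{-2p_j-1/k}.
\]
Multiply these inequalities over $j$.
\end{proof}

\begin{proofof}{Theorem~\ref{thm:square}, part 1}
Take $\delta=\epsilon$, $T=\frac\epsilon4\sqrt{n\ln n}$ and $\lambda'=\lambda-T$. Apply Lemma~\ref{lem:sidak} to
\[
\bw_j=2\ba_j-\vec1,\quad\lambda_j=2\lambda'-T\quad(j\le n),\qquad\bw_{n+1}=\vec1,\quad\lambda_{n+1}=T.
\]
Here $t$ is polylogarithmic in $n$. For large $n$ and $j\le n$, we have $\lambda_j-t\ge(1+\epsilon)\sqrt{n\ln n}$, so $p_j\le4n^{-(1+\epsilon)/2}$. Also $p_{n+1}=o(1)$.

By the AM--GM inequality,
\[
e^{\pm\eta\ip{\ba_j,\bx}-\eta\lambda'}\le\tfrac12e^{\pm\eta\ip{\bw_j,\bx}-\eta\lambda_j}+\tfrac12e^{\pm\eta\ip{\bw_{n+1},\bx}-\eta\lambda_{n+1}}.
\]
So $F_{\lambda'}$ is at least $1/n$ times the weight in Lemma~\ref{lem:sidak}, and
\[
\ln Z(\lambda-T)\ge-\ln n-2-8n^{(1-\epsilon)/2}.
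\]
Since $\eta T=\Omega_\epsilon(\sqrt n/\ln n)$, Theorem~\ref{thm:alg} applies for large $n$.
\end{proofof}

\begin{proofof}{Theorem~\ref{thm:rect}, part 1}
Take $\delta=1$ and $T=\lambda/2$. For $\bz\in\{-n,\dots,n\}^m$, let $Z_{\bz}$ be defined as $Z(T)$ is, with $\ip{\ba_j,\bx}-\bz(j)$ in place of $\ip{\ba_j,\bx}$. Then $Z_{\bz}=Z_{-\bz}$ by symmetry, so Theorem~\ref{thm:prekopa} gives $Z_{\bz}\le e^{1/2}Z(T)$.

For every $\bx$, some such $\bz$ satisfies $\|\bA\bx-\bz\|_\infty\le\frac12\le T$. Hence $\sum_{\bz}Z_{\bz}\ge1/M$, and
\[
Z(\lambda-T)=Z(T)\ge\frac1{2M(2n+1)^m}.
\]
If $\lambda\ge Km\ln^{5/2}(2n)$ for a large constant $K$, then $T\ge8/\eta$ and the right side is at least $e^{-\eta T/2}$. So Theorem~\ref{thm:alg} applies.
\end{proofof}

\section{Hardness below the Threshold}\label{sec:hard}
Fix an instance of Theorem~\ref{thm:pcp} on $g$ elements. Call $\bu\in\{\pm1\}^g$ \emph{far} if it leaves at least a $\phi$ fraction of the clauses unsplit. Each clause meets fewer than $b:=4b_0$ others, so we can greedily partition the clauses into $b$ classes, each consisting of disjoint clauses.

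Let $N$ be even, and let $L$ and $r$ be positive integers. We build a random $2r\times(N+g)$ matrix $\bA$ with entries in $\{0,1\}$, whose colorings are pairs $(\by,\bu)\in\{\pm1\}^N\times\{\pm1\}^g$. Independently for each $j\in[r]$:
\begin{enumerate}
\item Choose a uniformly random set $R_j\subseteq[N]$.
\item Choose a uniformly random class, keep each of its clauses independently with probability $1/2$, and let $H_j\subseteq[g]$ be the union of the kept clauses.
\item Add two rows, with values $\by(R_j)$ and $\by(R_j)+\bu(H_j)$.
\end{enumerate}
Let $Y$ be distributed as $\mathrm{Bin}(N,\frac12)-\frac N2$, and put
\[
q:=\Pr[|Y|\le L],\qquad\tau:=\Pr[Y=L],\qquad Q:=2^Nq^r.
\]

\begin{lemma}\label{lem:reduction}
There is a constant $c_1>0$ such that the following holds for large $g$. Suppose that
\[
2\sqrt N-1\le L\le N/2,\qquad r\le N,\qquad4\sqrt N\le2^g,\qquad\sqrt g\le\min\{L,c_1r\tau\}.
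\]
\begin{enumerate}
\item With probability at least $1-0.8^g$, at most $8^{-g}Q$ colorings in $\cS_{\bA}(L)$ have a far $\bu$.
\item If some assignment splits all clauses, then $|\cS_{\bA}(L)|\ge2^{-g}Q$ with probability $\Omega(1)$.
\end{enumerate}
\end{lemma}

We prove the lemma in Section~\ref{sec:reduction}, after deducing the theorems.

\begin{proofof}{Theorems~\ref{thm:square} and~\ref{thm:rect}, part 2}
Suppose first that the parameters satisfy Lemma~\ref{lem:reduction}, with $N$ polynomial in $g$. Take $L=\lfloor\lambda\rfloor$, so that $\cS_{\bA}(L)=\cS_{\bA}(\lambda)$.

If all clauses can be split, then with constant probability at most a $4^{-g}$ fraction of the good colorings have a far $\bu$. In that event, a sampler with total variation error at most $1/2$ outputs a $\bu$ that is not far with constant probability. So does a sampler supported on good colorings with min-entropy at least $\log_2|\cS_{\bA}(\lambda)|-g$. Such a $\bu$ certifies that we are in the first case of Theorem~\ref{thm:pcp}.

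For counting, $|\cS_{\bA}(\lambda)|\ge2^{-g}Q$ with constant probability in the first case, while $|\cS_{\bA}(\lambda)|\le8^{-g}Q$ with probability $1-o(1)$ in the second. An estimate within a factor $2^{g/2}$ distinguishes the two after repetition. Each of the three algorithms would thus put $\mathsf{NP}$ in $\mathsf{BPP}$, which implies $\mathsf{NP}=\mathsf{RP}$. So the instances are $(g/2)$-hard.

It remains to choose the parameters. Taking disjoint copies of a set splitting instance preserves both cases of Theorem~\ref{thm:pcp}. We may therefore take $g$ within a factor $2$ below any target that is at least the original number of elements. We use the local limit estimate
\[
\tau=\Theta\big(N^{-1/2}e^{-2L^2/N}\big)\qquad\text{for }L=O(\sqrt{N\ln N}).
\]

\paragraph{Square matrices.} Let $\lambda=C\sqrt n$, and take the target $c_0ne^{-4C^2}$ for a small constant $c_0$. The target is at least $c_0n^{2\epsilon}$, so a polynomially large $n$ suffices. Let $r=\lfloor n/2\rfloor$, and let $N$ be the largest even integer that is at most $n-g$. Then $2L^2/N\le2C^2+1$, so $r\tau=\Omega(\sqrt n\,e^{-2C^2})$. For small $c_0$, all conditions of Lemma~\ref{lem:reduction} hold. We make the matrix $n\times n$ by adding at most one zero row and one zero column, which multiplies all counts by the same factor.

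\paragraph{Rectangular matrices.} Take the target $c_0m^2/\lambda^2\ge c_0m^{2\epsilon}$, and let $r=\lfloor m/2\rfloor$ and $N=2\lfloor\lambda^2/8\rfloor$. Then $\tau=\Theta(1/\lambda)$, so the conditions again hold for small $c_0$. We add a zero row if $m$ is odd. The number of columns is $N+g\in[m,m^2]$.
\end{proofof}

\subsection{Proof of Lemma~\ref{lem:reduction}}\label{sec:reduction}

\paragraph{Far assignments.} Fix any $\by$ and a far $\bu$. The variable $\by(R_j)$ is distributed as $Y$ plus the integer $\by([N])/2$. Given $D:=\bu(H_j)$, both rows of pair $j$ are good only if $Y$ lies in a certain interval of $(2L+1-|D|)_+$ integers. The $2L+1$ most likely values of $Y$ have total probability $q$, and each has probability at least $\tau$. So both rows are good with conditional probability at most
\[
q-\tau\min\{|D|,2L+1\}.
\]

There are at least $g/4$ clauses, so some class contains at least $k:=\lceil\phi g/(4b)\rceil$ unsplit clauses. Given that this class is chosen, $D$ is a random subset sum of a list with at least $k$ nonzero integers. By the Littlewood--Offord inequality of Erd\H{o}s \cite{Erdos}, it takes each value with probability at most $1/\sqrt k$. Hence, for large $g$, we have $|D|\ge\sqrt k/8$ with overall probability at least $1/(2b)$.

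Since $\sqrt k/8\le\sqrt g\le L$, both rows are good with probability at most $q-c_2\tau\sqrt g$, for a constant $c_2>0$. Set $c_1:=c_2/3$. The pairs are independent, so the expected number of good colorings with a far $\bu$ is at most
\[
2^{N+g}q^re^{-c_2r\tau\sqrt g}\le(2e^{-3})^gQ\le10^{-g}Q.
\]
Markov's inequality proves the first part.

\paragraph{Satisfying assignments.} If $\bu$ splits all clauses, then $\bu(H_j)=0$ for every $j$. So $|\cS_{\bA}(L)|\ge X$, where $X$ counts the $\by$ with $\by([N])=0$ and $|\by(R_j)|\le L$ for all $j$. We have
\[
\E X=\binom N{N/2}q^r\ge\frac Q{2\sqrt N}\ge2\cdot2^{-g}Q.
\]
By the Paley--Zygmund inequality, it suffices to show that $\E X^2=O((\E X)^2)$.

Fix balanced $\by$ and $\by'$. Let $\bw$ be their entrywise product and $\rho:=\ip{\by,\by'}/N$. Let $f$ be the indicator of $|\bz([N])|\le2L$ on $\{\pm1\}^N$, and let $W_k$ be its Fourier weight at level $k$. Since $f$ is invariant under permutations, the probability that one random set is good for both $\by$ and $\by'$ is
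\[
P=\sum_{k=0}^NW_k\,\psi_k,\qquad\psi_k:=\E_{|J|=k}\prod_{i\in J}\bw(i),
\]
where $J$ is a uniformly random $k$-subset of $[N]$.

We have $W_0=q^2$ and $\sum_kW_k=q$, and $W_k=0$ for odd $k$. The top Fourier coefficient of $f$ is an alternating sum of the unimodal sequence $\Pr[Y=l]$, $|l|\le L$, whose terms are at most $1/\sqrt N$. Thus $W_N\le4/N$.

We claim that $|\psi_k|\le4\rho^2+4/N$ for $2\le k\le N-2$. Pair each coordinate on which $\bw$ has its minority sign with a distinct coordinate of the majority sign. This leaves $|\rho|N$ coordinates unpaired. If $J$ contains exactly one element of some pair, swapping within the first such pair flips the sign of the product. So $|\psi_k|$ is at most the probability that $J$ separates no pair.

By complementation, assume that $k\le N/2$, and reveal all but two elements of $J$. If the revealed elements separate a pair, then a specific coordinate must be among the last two, which has probability at most $4/N$. Otherwise the last two must both be unpaired or must form a pair, which has probability at most $4\rho^2+2/N$. This proves the claim.

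Hoeffding's inequality gives $1-q\le2e^{-2(L+1)^2/N}\le2e^{-8}$. Therefore
\[
\frac P{q^2}\le1+\frac{1-q}q\Big(4\rho^2+\frac4N\Big)+\frac4{Nq^2}\le\exp\Big(\frac{\rho^2}{100}+\frac5N\Big).
\]
For independent uniform balanced $\by$ and $\by'$, Hoeffding's inequality for sampling without replacement gives $\Pr[|\rho|\ge t]\le2e^{-Nt^2/4}$. Since $r\le N$, we conclude that
\[
\frac{\E X^2}{(\E X)^2}=\E_{\by,\by'}\Big(\frac P{q^2}\Big)^r\le e^5\,\E e^{N\rho^2/100}=O(1).
\]
This proves the second part.\qed

\end{document}
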